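\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Emb}{{\rm Emb}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Symp}{{\rm Symp}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\TM}{{\widetilde M}}
\newcommand{\TP}{{\widetilde P}}
\newcommand{\TA}{{\widetilde A}}
\newcommand{\Tom}{{\widetilde\omega}}
\newcommand{\om}{{\omega}}
\newcommand{\la}{{\lambda}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\si}{{\sigma}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\p}{{\partial}}
\newcommand{\NI}{{\noindent}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
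\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Small symplectic balls do not behave like points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the space of symplectic embeddings of a ball of capacity $c$
into a closed symplectic manifold $M$. As $c\to0$ these spaces converge,
up to homotopy, to the frame bundle of $M$. Anjos, K\c edra and
Pinsonnault ask whether the limit is reached once $c$ is small enough.
We show that it is not, for {\it any} closed symplectic manifold of
dimension at least $6$. For a dense set of small $c$ the embedding space
has rational homology in infinitely many degrees, carried by spheres that
contract as soon as the ball is shrunk. When $M=\C P^n$, $n\ge3$, this
happens for every rational $c<(n-1)/(n+1)$. In dimension $4$, where the
question was posed, every irrational linear torus is a counterexample for
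all small $c$. The classes are detected by parametric Gromov--Witten
invariants of families of blow ups.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $(M,\om)$ be a closed connected symplectic manifold of dimension
$2n$. Write $B(c)=\{z\in\C^n:\pi|z|^2\le c\}$, and let $\Emb(c)$ be the
space of symplectic embeddings $B(c)\to M$ with the $C^\infty$ topology.
Taking the derivative at the origin gives a map from $\Emb(c)$ to the
symplectic frame bundle $\Fr\,M$. Every compact family of embeddings can
be linearized after restriction to a small enough ball, so this map
becomes a weak homotopy equivalence in the direct limit $c\to0$.

The problem we address is whether this already happens for all
sufficiently small $c>0$. In other words, do small balls behave like
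points? They do in several rational $4$-manifolds, by work of
Lalonde--Pinsonnault~\cite{LP} and Pinsonnault~\cite{P}. More generally,
for rational surfaces of small Euler number the capacities fall into
chambers, on each of which the homotopy type of the embedding space is
constant~\cite{ALLP}. Anjos, K\c edra and Pinsonnault~\cite{AKP} recently
proved that any number of balls in $\C P^2$ of total capacity less than
$1$ behave like points. They pose the problem for all closed
$4$-manifolds \cite[Question~1]{AKP}, and note that it is open even for a
single ball.\footnote{They use unparametrized balls and compare with $M$
rather than $\Fr\,M$. The symplectomorphism group of a $4$-ball is
homotopy equivalent to $U(2)$, so their space is equivalent to
$\Emb(c)/U(2)$; see \cite[\S3]{AKP}.}
In higher dimensions Entov--Verbitsky~\cite{EV} obtain uniqueness results
for the smaller class of K\"ahler type embeddings, but we know of no
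closed manifold for which the problem had been decided.

Our main result shows that above dimension $4$ the answer is always
negative.

\begin{thm}\label{thm:main}
Suppose that $2n\ge6$. Let $A\in H_2(M;\Z)$ be represented by a map from
a closed connected oriented surface of genus $g$, and suppose that
$\om(A)>0$. Let $c>0$ be a rational multiple of $\om(A)$ such that
\begin{equation}\label{eq:range}
c\,\bigl(c_1(A)+2g\bigr)<(n-1)\,\om(A).
\end{equation}
Then, for infinitely many odd $d$, every path component of $\Emb(c)$
contains a sphere $S^d\to\Emb(c)$ such that
\smallskip

\NI{\rm (i)} its class in $H_d(\Emb(c);\Q)$ is nonzero;
\smallskip

\NI{\rm (ii)} its image in $\Emb(c')$ is null homotopic for every $c'<c$.
\end{thm}

Every $M$ has a class $A$ with $\om(A)>0$, and then (\ref{eq:range})
holds for all small $c$. This gives the following.

\begin{cor}\label{cor:main}
For every closed connected symplectic manifold $M$ of dimension $2n\ge6$
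there is $c_0>0$ with the following properties.
\smallskip

\NI{\rm (i)} For $c$ in an open dense subset of $(0,c_0)$, the space
$\Emb(c)$ is not weakly homotopy equivalent to $\Fr\,M$, and
$\Emb(c)/U(n)$ is not weakly homotopy equivalent to $M$.
\smallskip

\NI{\rm (ii)} For $c$ in a residual subset of $(0,c_0)$, the space
$\Emb(c)$ has nonzero rational homology in infinitely many degrees.
\smallskip

\NI{\rm (iii)} There is no open subinterval of $(0,c_0)$ on which all the
restriction maps $\Emb(c)\to\Emb(c')$ are weak homotopy equivalences.
\end{cor}

\begin{proof}
Choose $A$, and then $c_0$ such that (\ref{eq:range}) holds and
$\Emb(c)\ne\emptyset$ for $c<c_0$. The capacities to which the theorem
applies are dense in $(0,c_0)$, which proves (iii). A compact family of
embeddings of $B(c)$ extends to $B(c+\eta)$ for some $\eta>0$. The
extension of one of our spheres is nonzero in rational homology, because
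its restriction is. Hence, for each $d_0$, the set of $c$ such that
$H_d(\Emb(c);\Q)\ne0$ for some $d>d_0$ contains an open dense subset of
$(0,c_0)$. Intersecting these sets gives (ii). For (i) take $d_0=n^2+2n$:
a principal $U(n)$-bundle over a space equivalent to $M$ has no homology
above this degree.
\end{proof}

\begin{example}
(i) Let $M=\C P^n$, with lines of area $1$. When $n=2$ we have
$\Emb(c)\simeq\Fr\,M$ for all $c<1$ by~\cite{P}. When $n\ge3$ the theorem
applies to every rational $c<(n-1)/(n+1)$. For instance,
Proposition~\ref{prop:sphere} below gives a nonzero spherical class of
degree $7$ for balls of capacity $1/4$ in $\C P^3$.
\smallskip

\NI (ii) If $M$ is simply connected and $c_1$ is not a positive multiple
of $[\om]$, there is a spherical class with $\om(A)>0$ and $c_1(A)\le0$.
We may then take $c_0$ to be the Gromov width of $M$.
\end{example}

The proof of Theorem~\ref{thm:main} uses an $h$-principle that is not
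available in dimension $4$. A simpler argument of the same kind answers
the question of~\cite{AKP} in its original setting. Call a linear
symplectic form on $\T^4=\R^4/\Z^4$ {\bf irrational} if it is not a real
multiple of a rational form.

\begin{thm}\label{thm:four}
Let $M=\T^4$ with an irrational linear symplectic form. Then
$H_1(\Emb(c);\Q)$ is infinite dimensional for every sufficiently small
$c>0$. In particular, for such $c$ the space of unparametrized balls is
not homotopy equivalent to $\T^4$.
\end{thm}

Our method comes from McDuff~\cite{M2}. She blows up $M\times Z$ along a
section and studies the resulting bundle over $Z$ by means of parametric
Gromov--Witten invariants. In \cite[Prop.~5.3]{M2} she observes that a
class with nonzero invariant must have positive area, and so bounds the
size of the blow up. We apply this idea to classes $A-m\ell$, where
$\ell$ is a line in the exceptional divisor. Such a class has area zero
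when the size is $c=\om(A)/m$, and this size is small when $m$ is large.
We construct a sphere of blow ups of size $c$ which bounds a disc of
slightly smaller blow ups, in such a way that exactly one curve in class
$A-m\ell$ appears over the disc. If the sphere also bounded among blow
ups of size $c$, we would obtain a closed family with nonzero invariant.
But every closed family deforms to a pullback of the blow up of
$M\times M$ along the diagonal, and there the invariant vanishes for
reasons of dimension.

The facts about families of blow ups are collected in \S\ref{s:fam}. We
construct the disc in a local model in \S\ref{s:model}, and place the
model in the blow up of $M$ in \S\ref{s:high}. Theorem~\ref{thm:four} is
proved in \S\ref{s:four}.

\begin{rmk}
(i) Kronheimer~\cite{K} constructed spheres of symplectic forms on
$4$-manifolds from simultaneous resolutions of quotient singularities,
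and detected them by a count over a bounding disc. Our local model is a
version of his for curves of any genus and codimension. The new point is
that, when $n\ge3$, one member of the family is a neighborhood of a
subcritical isotropic surface. This allows us to put it into an arbitrary
blow up, meeting the exceptional divisor positively in as many points as
we like.
\smallskip

\NI (ii) Theorem~\ref{thm:four} is close to work of Smirnov~\cite{S}. He
uses the same classes of elliptic curves to show that blow ups of
suitably irrational $4$-tori have infinitely generated smoothly trivial
symplectic mapping class groups. We give a direct proof because it is
short and elementary. The linear embeddings used in it are due to
Polterovich; see Guth~\cite{Gu}.
\smallskip

\NI (iii) We do not show that Corollary~\ref{cor:main} (i) holds for
{\it every} small $c$, and our results say nothing about $\pi_0\Emb(c)$.
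Nor do we settle the case of $4$-manifolds with rational symplectic
class.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blowing up in families}\label{s:fam}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section sets up the invariant and shows that it vanishes on closed
families of balls.

We always regard $\phi\in\Emb(c)$ as extended to a slightly larger ball.
The blow up $(\TM,\Tom)$ along $\phi$ is obtained by removing the
interior of $\phi(B(c))$ and collapsing the Hopf circles on its boundary;
see \cite[Ch.~7]{MS}. Let $E\cong\C P^{n-1}$ be the exceptional divisor,
$e$ its Poincar\'e dual and $\ell$ the class of a line in $E$. Then
$H_2(\TM)=H_2(M)\oplus\Z\ell$, $e(\ell)=-1$ and $[\Tom]=[\om]-ce$. For
$\TA:=A-m\ell$ we have
\begin{equation}\label{eq:class}
e(\TA)=m,\qquad \Tom(\TA)=\om(A)-mc,\qquad c_1(\TA)=c_1(A)-(n-1)m.
\end{equation}

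Now let $Z$ be a manifold, possibly with corners. A smooth family of
symplectic embeddings $\phi_z:B(c(z))\to M$, $z\in Z$, gives a smooth
bundle $\TP\to Z$ with fiberwise symplectic forms and exceptional
divisors $E_z$. We call this a {\bf blow up family}. The first lemma is a
parametric form of the correspondence between balls and blow up forms
introduced in~\cite{M1}.

\begin{lemma}\label{le:lift}
Let $\TP\to Z$ be the blow up family of $\phi_z$. Let $\om_{z,r}$,
$r\in[0,1]$, be a smooth deformation of its fiberwise symplectic forms,
such that $\om_{z,r}$ is nondegenerate on $E_z$ and has class
$[\om]-c(z,r)e$. Then there are embeddings
$\phi_{z,r}:B(c(z,r))\to M$, with $\phi_{z,0}=\phi_z$, whose blow up
family is isomorphic to $(\TP\times[0,1],\om_{z,r})$. The isomorphism
preserves the exceptional divisors and is the identity at $r=0$.
\end{lemma}

\begin{proof}
The forms $\om_{z,r}|_{E_z}/c(z,r)$ are cohomologous. Moser's argument
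therefore extends the given identification of $E_z$ with the standard
$\C P^{n-1}$ from $r=0$ to all $r$. By homotopy invariance of vector
bundles, the identification of its symplectic normal bundle with the
tautological bundle also extends. The symplectic neighborhood theorem
with parameters now identifies a neighborhood of $E_z$, with the form
$\om_{z,r}$, with a neighborhood of the exceptional divisor in the blow
up of $\C^n$ of size $c(z,r)$. We may take this to be the given
identification at $r=0$.

Blowing down gives a smooth family of closed symplectic manifolds
$M_{z,r}$, each containing a parametrized copy of $B(c(z,r))$, with
$M_{z,0}=M$. The symplectic class of $M_{z,r}$ pulls back to
$[\om_{z,r}]+c(z,r)e=[\om]$, so it is independent of $r$. Hence Moser's
argument gives symplectomorphisms $M_{z,r}\to M_{z,0}$ that depend
smoothly on $(z,r)$. Their restrictions to the balls are the
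$\phi_{z,r}$.
\end{proof}

Next we state the properties of parametric Gromov--Witten invariants
that we need. These invariants were constructed by L\^e--Ono~\cite{LO}
using the virtual moduli cycle; see also \cite[\S4]{M2} and
\cite{BL,LT}.

\begin{prop}\label{prop:GW}
Let $Q\to Z$ be a smooth symplectic bundle with closed $2n$-dimensional
fiber $Y$. Let $C\in H_2(Y;\Z)$ be a nonzero class invariant under the
monodromy, let $g\ge0$, and suppose that
$$
h:=(n-3)(g-1)-c_1(C)>0.
$$
Then there is a class $\gamma(C,g)\in H^{2h}(Z;\Q)$ with the following
properties.
\smallskip

\NI{\rm (i)} It is natural under pullback, and does not change when the
fiberwise forms are deformed through symplectic bundles.
\smallskip

\NI{\rm (ii)} Let $Z$ be closed and oriented of dimension $2h$, and let
$J_z$ be tame almost complex structures on the fibers. Consider the pairs
$(z,u)$, where $u$ is an unmarked $J_z$-holomorphic stable map of genus
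$g$ and class $C$. Suppose that there are finitely many, and that each is
an embedded curve which is regular as a solution of the parametrized
equation. Then $\langle\gamma(C,g),[Z]\rangle$ is their signed count.
\end{prop}

\begin{lemma}\label{le:vanish}
If $h>n$, then $\gamma(\TA,g)=0$ for every blow up family of constant
size over a compact base $Z$.
\end{lemma}

\begin{proof}
Choose a compatible Hermitian structure on $TM$. Applying Moser's
argument to the exponential maps gives a smooth family of Darboux charts
$\psi_x$, $x\in M$, defined on balls of a fixed radius in $T_xM$, with
$\psi_x(0)=x$ and $d\psi_x(0)={\rm id}$. Blowing up by a small amount
$\eps$ in these charts gives a bundle over $M$. This is the blow up of
$M\times M$ along the diagonal considered in~\cite{M2}.

Let $\phi_z$ define the given family and put $x(z)=\phi_z(0)$. Deform the
germs $f_z=\psi_{x(z)}^{-1}\phi_z$ to their derivatives through the germs
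$f_z(r\,\cdot)/r$, and then deform these derivatives to unitary maps by
polar decomposition. Since $Z$ is compact, the whole deformation is
defined on $B(\eps)$, and stays in the charts, if $\eps$ is small. So, by
first shrinking the balls, we can deform the given bundle to the pullback
by $x:Z\to M$ of the bundle over $M$. Now use
Proposition~\ref{prop:GW} (i) and the fact that $H^{2h}(M;\Q)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The local model}\label{s:model}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we put explicit forms on the family of affine bundles
that deform a negative vector bundle over a curve. We then show that one
member of the family can be compressed towards an isotropic surface while
preserving finitely many fibers. Throughout, $n\ge3$.

Let $(\Si,j)$ be a closed connected Riemann surface of genus $g$, and let
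$$
\pi:N=L_1\oplus\dots\oplus L_{n-1}\to\Si
$$
be a sum of holomorphic line bundles, each of degree at most $-2$. Give
$L_k$ a Hermitian metric whose Chern connection $\nabla$ has curvature
$i\kappa_k$, where $\kappa_k$ is a positive area form. Hermitian products
are complex linear in the first variable. We do not distinguish between
forms on $\Si$ and their pullbacks to $N$.

Let
$$
\Hh=\{s\in\Omega^{0,1}(\Si,N):d^\nabla s=0\}
$$
be the space of harmonic forms, so that $\Hh\cong H^1(\Si,N)$. Since
$H^0(\Si,N)=0$, Riemann--Roch gives
\begin{equation}\label{eq:RR}
\dim_\C\Hh=(n-1)(g-1)-\deg N.
\end{equation}
For $s\in\Hh$ define a $2$-form on $\Si$ by
$a_s(X,Y)=\IM\langle s(X),s(Y)\rangle$. Then $a_s(X,jX)=|s(X)|^2$, and we
set $\|s\|^2=\int_\Si a_s$.

The map $s\mapsto\langle\cdot,s\rangle$ identifies $\Hh$ antilinearly
with $H^0(K_\Si\otimes N^*)$. Each $K_\Si\otimes L_k^*$ has degree at
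least $2g$, and so is base point free. Since there are at least two
summands, we can choose $s_1\in\Hh$ which vanishes nowhere and has
$\|s_1\|=1$. Then $\si:=a_{s_1}$ is an area form of total area $1$. Using
a fixed linear right inverse of $d$, choose $1$-forms $\nu_s$ on $\Si$
with
$$
d\nu_s=\|s\|^2\si-a_s .
$$
They depend quadratically on $s$, and vanish when $s$ is a multiple of
$s_1$.

Let $v$ be the tautological section of $\pi^*N$. Thus $\nabla v$ is the
vertical projection $TN\to\pi^*N$. For $s\in\Hh$ put
$$
\Theta_s=\nabla v+s,\qquad
\la_s=\tfrac12\IM\langle\nabla v,v\rangle+\IM\langle s,v\rangle+\nu_s,
\qquad \kappa=\tfrac12\sum_k|v_k|^2\kappa_k .
$$
The pair $(d\pi,\Theta_s)$ identifies $TN$ with $\pi^*(T\Si\oplus N)$.
Let $J_s$ be the almost complex structure on $N$ which makes this
identification complex linear. Then $J_0$ is the usual complex structure,
and a section $f$ of $N$ has $J_s$-holomorphic graph precisely when
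\begin{equation}\label{eq:CR}
\bar\p f+s=0.
\end{equation}

\begin{lemma}\label{le:pos}
For $t\ge0$ and $0\neq X\in TN$ we have $(d\la_s+t\si)(X,J_sX)\ge0$.
Equality holds only if $s=0$, $t=0$ and $X$ is tangent to the zero
section.
\end{lemma}

\begin{proof}
Because $d^\nabla s=0$, differentiating the first two terms of $\la_s$
and evaluating on $(X,Y)$ gives
$$
\kappa(X,Y)+\IM\langle\nabla_Yv,\nabla_Xv\rangle
+\IM\langle s(Y),\nabla_Xv\rangle+\IM\langle\nabla_Yv,s(X)\rangle .
$$
This equals $\IM\langle\Theta_sY,\Theta_sX\rangle+(\kappa+a_s)(X,Y)$.
Hence
\begin{equation}\label{eq:form}
d\la_s(X,Y)=\IM\langle\Theta_sY,\Theta_sX\rangle+
\bigl(\kappa+\|s\|^2\si\bigr)(X,Y).
\end{equation}
The quantity in the lemma is therefore the sum of $|\Theta_sX|^2$ and the
value of $\kappa+(\|s\|^2+t)\si$ on $(d\pi X,j\,d\pi X)$. The result
follows since $\kappa$ is positive on $T\Si$ wherever $v\ne0$.
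\end{proof}

Put $K=\{|v|\le2\}\subset N$. Choose a cutoff function $\chi$ on $K$
which is $1$ near $\{|v|\le1\}$ and $0$ near $\p K$. Given $\delta>0$,
set
$$
D=\{s\in\Hh:\|s\|\le\delta\},\qquad s_0=\delta s_1,\qquad
\Omega_s=d\bigl(\chi\la_s+(1-\chi)\la_{s_0}\bigr),\quad s\in D.
$$
As $\delta\to0$, the forms $\Omega_s$ converge uniformly to $d\la_0$,
which is nondegenerate on $\{1\le|v|\le2\}$. We fix $\delta$ so small
that all the $\Omega_s$ are nondegenerate there. Note that
$\Omega_s=\Omega_{s_0}$ near $\p K$, and that all the $\Omega_s$ have the
same restriction to each fiber of $N$. Moreover
$\Omega_{s_0}=d\la_{s_0}$ is symplectic, and the zero section is
isotropic for it because $\nu_{s_0}=0$.

Now fix distinct points $p_1,\dots,p_m\in\Si$ and let $F\subset K$ be the
union of the fibers over them. By (\ref{eq:form}), $F$ is a symplectic
submanifold of $(K,\Omega_{s_0})$, which the zero section meets
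transversally and positively.

\begin{lemma}\label{le:shrink}
For every neighborhood $U$ of the zero section there is an embedding
$\Phi:K\to U\cap K$, homotopic in $K$ to the identity, such that
$\Phi^{-1}(F)=F$ and $\Phi^*\Omega_{s_0}=\mu\,\Omega_{s_0}$ for some
constant $\mu>0$.
\end{lemma}

\begin{proof}
It suffices to find a Liouville vector field $V$ on $K$ that is tangent
to $F$ and satisfies $V(|v|^2)\ge\frac12|v|^2$. We can then take $\Phi$
to be its flow for a large negative time.

Write $s,\Theta,a$ for $s_0,\Theta_{s_0},a_{s_0}=\delta^2\si$. Let $\xi$
be a vector field on $\Si$, to be chosen below, and let $b=s(\xi)$, a
section of $N$. Consider the primitive
$\la'=\la_{s_0}-\frac12d\,\IM\langle b,v\rangle$ of $\Omega_{s_0}$.
Substituting $\nabla v=\Theta-s$ gives
$$
2\la'=\IM\langle\Theta,v+b\rangle+\IM\langle s-\nabla b,v\rangle
+\iota_\xi a .
$$
Define $V$ by $\iota_V\Omega_{s_0}=\la'$. Comparing with (\ref{eq:form}),
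we find that
$$
2\,\Theta(V)=v+b,\qquad 2\,d\pi(V)=\xi+w,
$$
where $w\in\pi^*T\Si$ is determined by
\begin{equation}\label{eq:w}
\iota_w(a+\kappa)=\IM\langle s-\nabla b,v\rangle-\iota_\xi\kappa .
\end{equation}
It follows that $2\nabla_Vv=v-s(w)$, and so
\begin{equation}\label{eq:grow}
V(|v|^2)=|v|^2-\RE\langle s(w),v\rangle .
\end{equation}

Choose disjoint coordinate discs centered at the $p_i$, with radial
coordinate $r$. Given $\eps>0$, let $\theta(r)\in[0,1]$ be a smooth
function which is $1$ near $0$, is supported in $\{r\le\eps\}$, and
satisfies $|r\theta'(r)|\le\eps$. Such functions exist because
$\int_0^\eps dr/r=\infty$. Put $\xi=\theta(r)\,r\p_r$ on each disc, and
extend $\xi$ and $\theta$ by zero. At $p_i$ we have $\xi=0$ and
$\nabla b=s$. Hence $w=0$ and $d\pi(V)=0$ along $F$, so that $V$ is
tangent to $F$.

Further, $\xi=O(\eps)$ and $\nabla b=\theta s+O(\eps)$, uniformly on
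$\Si$. Since $a$ is an area form, (\ref{eq:w}) shows that on $K$
$$
w=(1-\theta)w_0+O(\eps|v|),\qquad\mbox{where }\
\iota_{w_0}(a+\kappa)=\IM\langle s,v\rangle .
$$
Because $s(jw_0)=-i\,s(w_0)$, we have
$$
-\RE\langle s(w_0),v\rangle=\IM\langle s(jw_0),v\rangle
=(a+\kappa)(w_0,jw_0)\ge0.
$$
Therefore (\ref{eq:grow}) gives $V(|v|^2)\ge(1-O(\eps))|v|^2$, which is
the required bound when $\eps$ is small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The higher dimensional case}\label{s:high}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We deduce Theorem~\ref{thm:main} from the following more precise
statement.

\begin{prop}\label{prop:sphere}
Let $n\ge3$, let $A$ and $g$ be as in Theorem~\ref{thm:main}, and let $m$
be a positive integer such that
\begin{equation}\label{eq:m}
\begin{split}
&(n-1)m\ge c_1(A)+2g+2n-4,\\
&h:=(n-1)m-c_1(A)+(n-3)(g-1)>n.
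\end{split}
\end{equation}
Put $c=\om(A)/m$. Then every path component of $\Emb(c)$ contains a
sphere of dimension $2h-1$ with properties {\rm (i)} and {\rm (ii)} of
Theorem~\ref{thm:main}.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are infinitely many positive integers $k$ for which $m=k\om(A)/c$
is an integer. The class $kA$ is represented by a connected surface of
genus $kg$. By (\ref{eq:range}), the number $(n-1)m-kc_1(A)-2kg$ is a
fixed positive multiple of $k$. Hence the triple $(kA,kg,m)$ satisfies
(\ref{eq:m}) for large $k$, and $h\to\infty$ as $k\to\infty$.
\end{proof}

The rest of this section proves the proposition. Fix $\phi\in\Emb(c)$,
let $(\TM,\Tom)$ be the corresponding blow up, and put $\TA=A-m\ell$. By
(\ref{eq:class}), $\Tom(\TA)=0$. The first inequality in (\ref{eq:m})
says that $c_1(\TA)+2g-2\le-2(n-1)$. We can therefore choose the bundle
$N$ of \S\ref{s:model} so that
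\begin{equation}\label{eq:deg}
\deg N+2-2g=c_1(\TA).
\end{equation}
Then $\dim_\C\Hh=h$ by (\ref{eq:RR}). This is also the number attached to
$(\TA,g)$ in Proposition~\ref{prop:GW}.

\begin{lemma}\label{le:embed}
For some $\mu>0$ there is an embedding $\iota:K\to\TM$ with
$$
\iota^*\Tom=\mu\,\Omega_{s_0},\qquad \iota^{-1}(E)=F,\qquad
\iota_*[\Si]=\TA.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{le:shrink} it is enough to construct such an embedding,
with $\mu=1$, on some neighborhood of the zero section $\Si$.
\medskip

\NI{\bf Step 1:} {\it A smooth surface.}\,
By the relative Darboux theorem there are symplectic embeddings $\iota_i$
of neighborhoods of the points $p_i$ in $(K,\Omega_{s_0})$ into $\TM$,
with disjoint images, under which $F$ corresponds to $E$. They restrict
to isotropic embeddings of small discs $\Delta_i\subset\Si$, each meeting
$E$ once, transversally and positively.

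A punctured tubular neighborhood of $E$ is homotopy equivalent to
$S^{2n-1}$. Hence each disc can be capped off in it, giving a sphere in
class $-\ell$. Join these $m$ spheres by tubes in $\TM\setminus E$ to a
surface of genus $g$ that represents $A$ and is disjoint from $E$. By
general position we get a smooth embedding $f:\Si\to\TM$ in class $\TA$
which equals $\iota_i$ on $\Delta_i$ and meets $E$ only at the $p_i$.
\medskip

\NI{\bf Step 2:} {\it Making it isotropic.}\,
We use Gromov's relative $h$-principle for isotropic immersions into a
contact manifold \cite[\S3.4]{G}, \cite[Ch.~7]{CE}. It says the
following. Suppose that a map from a compact manifold $S$ is an isotropic
immersion near $\p S$, and that its differential there extends to an
injective isotropic bundle map from $TS$ to the pullback of the contact
distribution. Then the map is homotopic, relative to a neighborhood of
$\p S$, to an isotropic immersion.

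Since $\Tom(\TA)=0$, we can write $\Tom=d\beta$ on a tubular neighborhood
$U$ of $f(\Si)$. Choose $y:\Si\to\R$ with $dy=f^*\beta$ on each
$\Delta_i$. Let $S$ be the complement in $\Si$ of smaller open discs
about the $p_i$, and consider the map $(f,y)$ from $S$ to the contact
manifold $\bigl((U\setminus E)\times\R,\ker(dy-\beta)\bigr)$. It is an
isotropic immersion near $\p S$. The space of injective isotropic linear
maps $\R^2\to\C^n$ is homotopy equivalent to $U(n)/U(n-2)$, which is
$2$-connected because $n\ge3$. So the required bundle map exists.

Apply the $h$-principle and project to $U$. We obtain an isotropic
immersion of $\Si$ in class $\TA$ which equals $\iota_i$ near $p_i$ and
has no other intersections with $E$. Since $2\dim\Si<2n$, small
Hamiltonian perturbations of its sheets, supported away from the $p_i$,
make it an embedding $f'$.
\medskip

\NI{\bf Step 3:} {\it The neighborhood.}\,
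The symplectic normal bundles of the isotropic surfaces $\Si\subset K$
and $f'(\Si)\subset\TM$ have complex rank $n-2$. Their degrees are the
two sides of (\ref{eq:deg}), so they are isomorphic. Because the
structure group is connected, we may choose an isomorphism that agrees
near $p_i$ with the one induced by $\iota_i$. The relative form of
Weinstein's isotropic neighborhood theorem now extends $f'$ to a
symplectic embedding of a neighborhood of $\Si$, equal to $\iota_i$ near
$p_i$. If the neighborhood is small enough, the preimage of $E$ is
exactly its intersection with $F$.
\end{proof}

We now identify $K$ with its image under $\iota$. For $s\in D$, define a
closed form $\om_s$ on $\TM$ to be $\mu\,\Omega_s$ on $K$ and $\Tom$
elsewhere. Then
$$
\om_{s_0}=\Tom,\qquad[\om_s]=[\Tom],\qquad\om_s|_E=\Tom|_E .
$$
The form $\om_s$ is nondegenerate outside $\{|v|<1\}$. Hence the
structures $J_s$ on $\{|v|\le1\}$ extend to a smooth family of almost
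complex structures on $\TM$, still called $J_s$, which are $\om_s$-tame
outside $\{|v|<1\}$.

Since $e(\TA)=m$ and $K$ retracts to $\Si$, the class $e$ has a closed
representative $\tau$ which equals $m\si$ on $K$. By Lemma~\ref{le:pos}
and compactness there is $t_0>0$ such that $\om_s+t\tau$ tames $J_s$, and
is nondegenerate on $E$, for all $(s,t)$ in
$$
\Pi:=\bigl(D\times[0,t_0]\bigr)\setminus\{(0,0)\}.
$$
The class of this form is $[\om]-(c-t)e$.

\begin{lemma}\label{le:one}
There is exactly one pair $(s,u)$, where $s\in D$ and $u$ is a
$J_s$-holomorphic stable map of genus $g$ and class $\TA$. It consists of
$s=0$ and the zero section, and it is regular as a solution of the
parametrized equation.
\end{lemma}

\begin{proof}
We have $\int u^*\om_s=\Tom(\TA)=0$. By Lemma~\ref{le:pos} the integrand
is nonnegative, and so it vanishes identically. The same lemma then shows
that $s=0$ and that every nonconstant component of $u$ maps to $\Si$.
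Since $e(\TA)\ne0$, the total degree over $\Si$ is one. Thus one
component maps isomorphically onto $\Si$ and the others are constant. The
first component accounts for all the genus, so the others would form
trees of constant spheres. Stability excludes this.

For an embedded curve, regularity is equivalent to surjectivity of the
normal part of the linearized equation. By (\ref{eq:CR}) this is the map
$(f,s)\mapsto\bar\p f+s$ from $\Omega^0(\Si,N)\oplus\Hh$ to
$\Omega^{0,1}(\Si,N)$. It is an isomorphism by Hodge theory, since
$H^0(\Si,N)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
The set $\Pi$ is star shaped about $(0,t_0)$, hence contractible. Apply
Lemma~\ref{le:lift} to a contraction of $\Pi$ that fixes $(s_0,0)$. This
identifies the family $(\TM,\om_s+t\tau)$ with the blow up family of some
embeddings
$$
\phi_{s,t}:B(c-t)\to M,\qquad(s,t)\in\Pi,
$$
where $\phi_{s_0,0}$ is isotopic to $\phi$. Our sphere is
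$$
\p D=S^{2h-1}\to\Emb(c),\qquad s\mapsto\phi_{s,0}.
$$
Given $c'<c$, choose $t_1\in(0,t_0]$ with $c-t_1\ge c'$. The restrictions
to $B(c')$ of the $\phi_{s,t}$, for $(s,t)$ in
$(\p D\times[0,t_1])\cup(D\times\{t_1\})$, contract the sphere in
$\Emb(c')$. This proves (ii).

Suppose that (i) fails. A sphere has no nonzero Pontryagin classes in
positive degree, so ours then vanishes in the rational oriented bordism
of $\Emb(c)$. Hence for some $k\ge1$ there is a compact oriented manifold
$W$, whose boundary is $k$ copies of $\p D$, and a smooth family
$\phi_z\in\Emb(c)$, $z\in W$, that restricts to our sphere on each copy.

Form the closed oriented $2h$-manifold $Z$ by attaching $k$ copies of $D$
to $W$. Glue the blow up family over $W$ to the family $(\TM,\om_s)$ over
each disc, using the identification above over $\p D$. We first
reparametrize near the boundaries so that the result is smooth. This
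gives a bundle $\TP\to Z$ with exceptional divisors $E_z$ and fiberwise
closed forms $\om_z$ of class $[\om]-ce$. These forms are symplectic
except over the centers of the discs.

Extend the $J_s$ over $W$ to $\om_z$-tame structures $J_z$, and extend
$\tau$ over $W$ to fiberwise closed forms $\tau_z$ of class $e$. Fix
$t\in(0,t_0]$ so small that, for $z\in W$ and $0\le t'\le t$, the form
$\om_z+t'\tau_z$ tames $J_z$ and is nondegenerate on $E_z$. Then
$(\TP,\om_z+t\tau_z)$ is a symplectic bundle over $Z$, and every $J_z$ is
tame. We compute its invariant in two ways.

There are no curves in class $\TA$ over $W$, because there $\om_z$ tames
$J_z$ and $\om_z(\TA)=0$. By Lemma~\ref{le:one} there is one regular
curve over each disc. The $k$ discs carry the same family and the same
orientation. Therefore Proposition~\ref{prop:GW} (ii) gives
$$
\langle\gamma(\TA,g),[Z]\rangle=\pm k\ne0.
$$

On the other hand, let $\rho:Z\to[0,1]$ be a smooth function which is
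supported in the interiors of the discs and equals $1$ at their centers.
Then $(\TP,\om_z+t\rho(z)\tau_z)$ is a blow up family: it is given by
$\phi_z$ over $W$ and by $\phi_{s,t\rho(s)}$ over the discs. Deform
$\rho$ linearly to the constant function $1$. By Lemma~\ref{le:lift},
$(\TP,\om_z+t\tau_z)$ is also a blow up family, of constant size $c-t$.
Since $h>n$, Lemma~\ref{le:vanish} gives $\gamma(\TA,g)=0$. This
contradiction proves (i).
\end{proof}

\begin{rmk}
Let $c$ be as in Theorem~\ref{thm:main} and let $\phi\in\Emb(c)$. The
group $\Symp\,M$ fibers over the orbit of $\phi$, which is a union of
components of $\Emb(c)$, and also over $\Fr\,M$. Our spheres are
nontrivial in the first base and trivial in the second. Hence the
inclusion of the stabilizer of $\phi$ into the stabilizer of the frame
$d\phi(0)$ is not a weak homotopy equivalence.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
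\section{The $4$-dimensional case}\label{s:four}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove Theorem~\ref{thm:four}. Here $g=m=1$, and the capacities are
small because the area of $A$ is small. Instead of blowing up, we count
tori in $M=\T^4$ through the center of the ball. No virtual techniques
are needed.

Let $A\in H_2(M;\Z)$ be primitive and let $Z$ be a closed oriented
surface. Given a family of points $x_z\in M$ and tame structures $J_z$,
$z\in Z$, consider the pairs $(z,u)$, where $u$ is a $J_z$-holomorphic
curve of genus one and class $A$ with a marked point mapping to $x_z$.
The space of such pairs has expected dimension zero. It is compact,
because $\pi_2(M)=0$ rules out both bubbling and degeneration of the
domain. All its curves are simple, because $A$ is primitive. Hence, when
it is regular, its signed count is a homotopy invariant of the family.
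{\it This count is zero}, since we may deform $J_z$ to a constant generic
linear complex structure, which has no compact curves.

Write $T_a=\C/\sqrt a\,(\Z+i\Z)$ for the square torus of area $a$, and
$D^2(r)\subset\C$ for the closed disc of area $r$. Let
$V=\frac12\int_M\om^2$.

\begin{lemma}\label{le:tori}
If $\om$ is irrational, there is a dense set of $a>0$ with the following
property. For every $r<V/a$ there is a symplectic embedding
$T_a\times D^2(r)\to M$ that takes $[T_a]$ to a primitive class.
\end{lemma}

\begin{proof}
Suppose that $\om(u,\cdot)$ were a multiple of a rational functional for
every $u\in\Z^4$. For independent $u,u'$ the functionals $\om(u,\cdot)$
and $\om(u',\cdot)$ are independent. Considering $u+u'$ then shows that
the two multiples have rational ratio, so that $\om$ would be a multiple
of a rational form.

Hence $\Z^4$ has a basis $u,u_1,u_2,u_3$ for which $\om(u,u_1)$ and
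$\om(u,u_2)$ are rationally independent. For $p,q\in\Z$, the vectors $u$
and $u_3+pu_1+qu_2$ span a primitive sublattice, and the areas of these
sublattices are dense in $\R$. Take one of area $a>0$ and let
$P\subset\R^4$ be its span. The corresponding subtorus is
symplectomorphic to $T_a$. Projecting $\Z^4$ along $P$ to the symplectic
complement $P^\om$ gives a lattice of covolume $V/a$. The product of the
subtorus with an open fundamental parallelogram of this lattice embeds
symplectically in $M$, and $D^2(r)$ embeds symplectically in the
parallelogram.
\end{proof}

For $s\in\C$ with $|s|^2\le\frac12$, consider the linear
symplectomorphism of $\C^2$
$$
\Psi_s(z_1,z_2)=\frac{(z_1+s\bar z_2,\ z_2+s\bar z_1)}{\sqrt{1-|s|^2}},
\qquad\Psi_s^{-1}=\Psi_{-s}.
$$
Let $J_s$ be the pullback of the standard complex structure by $\Psi_s$.
It descends to $T_a\times\C$.

\begin{lemma}\label{le:loop}
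There is a constant $R>6$ such that the following hold whenever
$0<c<2a$.
\smallskip

\NI{\rm (i)} For $|s|^2=\frac12$, the map $\Psi_{-s}$ induces an
embedding $\phi_s:B(c)\to T_a\times D^2(Ra)$.
\smallskip

\NI{\rm (ii)} Suppose that $T_a\times D^2(Ra)$ is symplectically embedded
in $M$, and extend the $J_s$ to tame structures on $M$. A nonconstant
closed connected $J_s$-holomorphic curve through $(0,0)$ of area less
than $c$ exists only if $s=0$, and then its image is $T_a\times\{0\}$.
This torus is regular as a solution of the parametrized problem with the
point constraint.
\end{lemma}

\begin{proof}
Let $|s|^2=\frac12$. A nonzero lattice vector $(\zeta,0)$ has
$|\Psi_s(\zeta,0)|^2=3|\zeta|^2\ge3a$. This exceeds $4c/\pi$, the square
of the diameter of $B(c)$, so $\phi_s$ is injective. On its image
$\pi|z_2|^2\le3c<6a$. This proves (i).

For (ii) rescale so that $a=1$. The $J_s$ form a compact family of
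translation invariant compatible structures on $T_1\times\C$. By the
monotonicity lemma there is $R>6$ such that a connected curve through
$(0,0)$ of area less than $2$ cannot reach the boundary of
$T_1\times D^2(R)$. Such a curve therefore lies in $T_1\times\C$, and its
class is a positive multiple of $[T_1]$. The closed form
$$
(dz_1+s\,d\bar z_2)\wedge(dz_2+s\,d\bar z_1)
$$
has type $(2,0)$ for $J_s$, and so vanishes on the curve. Its integral
over $T_1$ is $s\int dz_1\wedge d\bar z_1$. Hence $s=0$, and then $z_2$
is constant on the curve.

Evaluating the same form on graphs $z_2=f(z_1)$ shows that the normal
linearization, including the point constraint, is
$(f,s)\mapsto(\p f/\p\bar z_1+s,\ f(0))$. This is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $c$ satisfy $Rc^2<V$. By Lemma~\ref{le:tori} there are infinitely
many distinct numbers $a_i\in(c/2,c)$ for which $T_{a_i}\times D^2(Ra_i)$
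embeds in $M$ with primitive torus class $A_i$. For each $i$,
Lemma~\ref{le:loop} (i) gives a loop $\Lambda_i$ in $\Emb(c)$. We claim
that these loops are linearly independent in $H_1(\Emb(c);\Q)$.

If not, some nontrivial finite integral combination $\sum k_i\Lambda_i$
bounds a family $\phi_z$ parametrized by a compact oriented surface $W$.
Attach discs $\{|s|^2\le\frac12\}$ to its boundary circles to get a
closed surface $Z$. Over a disc belonging to $\Lambda_i$ use the point
$(0,0)$ of the $i$th model and the structures $J_s$, extended to $M$. On
the boundary circle $J_s$ is standard on the ball $\phi_s(B(c))$. So over
$W$ we may take $x_z=\phi_z(0)$ and extend the family by tame structures
$J_z$ that are standard on $\phi_z(B(c))$.

Choose $i$ with $k_i\ne0$ and count tori in class $A_i$. There are none
over $W$, because a curve through the center of a standard ball of
capacity $c$ has area at least $c>a_i$. By Lemma~\ref{le:loop} (ii) there
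are none over the discs belonging to the other loops, since $A_i$ is not
a positive multiple of any other $A_{i'}$. Each disc belonging to
$\Lambda_i$ contributes one regular curve, and all have the same sign.
Hence the count is $\pm k_i$, whereas we saw above that it is zero. This
proves the claim.

Finally, if $\Emb(c)/U(2)$ were weakly homotopy equivalent to $\T^4$,
then $\Emb(c)$ would have finite dimensional rational homology. This
gives the last statement of the theorem.
\end{proof}

\end{document}
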